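\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\nr}{\operatorname{nr}}

\begin{document}
\title{Doubly fibered $4$-manifolds with hyperbolic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed $4$-manifold is constructed which is a surface bundle over a surface in two
inequivalent ways and has Gromov hyperbolic fundamental group. In particular, the fibering
of an atoroidal surface bundle need not be unique. The manifold is a locally CAT(0)
branched cover of a product of two arithmetic hyperbolic surfaces. Both of its monodromy
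groups are convex cocompact, its signature is nonzero, and it carries no complex structure.
\end{abstract}

\maketitle

\section{Introduction}

Surface bundles over surfaces are often studied by comparison with $3$-manifolds which
fiber over the circle. By the work of Thurston, such a $3$-manifold is hyperbolic as soon
as it is atoroidal, and a hyperbolic $3$-manifold may fiber in many different ways. In
dimension $4$ multiple fiberings are much harder to come by. To be precise, by a
\emph{fibering} of a closed oriented $4$-manifold $M$ we mean a smooth bundle projection
whose base and fiber are closed, connected, oriented surfaces of genus at least $2$. Two
fiberings are \emph{equivalent} if they have the same fiber subgroup in $\pi_1(M)$, and
$M$ is \emph{atoroidal} if $\pi_1(M)$ contains no $\Z^2$.

Johnson \cite{J} showed that $M$ has only finitely many fiberings, and Salter \cite{S1}
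showed that the fibering is unique if the monodromy is nontrivial and lies in the Johnson
kernel. The classical manifolds with two fiberings are the products and their branched
covers due to Kodaira \cite{Ko} and Atiyah \cite{At} (see also \cite{CR,Ch}). Salter
\cite{S2} constructed manifolds with arbitrarily many fiberings by gluing products along
circle bundles. The products, the Atiyah--Kodaira manifolds and Salter's manifolds all
contain essential tori. On the other hand, atoroidal surface bundles over surfaces were
constructed by Kent and Leininger \cite{KL}, by a method which produces one monodromy
representation and gives no second fibering. The comparison with dimension $3$ thus leads
to the following

\vspace{2mm}

{\bf Problem} \hspace{2mm} {\it Is the fibering of an atoroidal surface bundle over a
surface unique? Is it unique at least when the fundamental group is Gromov hyperbolic?}

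\vspace{2mm}

Both questions have a negative answer.

\begin{theorem}\label{main}
There are closed oriented hyperbolic surfaces $B$, $F$ and a finite branched cover
$\pi:M\to B\times F$, branched over a disjoint union of totally geodesic surfaces, with
the following properties.
\begin{itemize}
\item[(1)] The projections $M\to B$ and $M\to F$ are inequivalent fiberings.
\item[(2)] The pull-back of the product metric is locally CAT(0), and the universal cover
of $M$ contains no flat plane. Consequently $\pi_1(M)$ is Gromov hyperbolic.
\end{itemize}
\end{theorem}

{\bf Remarks} \hspace{2mm} By Farb and Mosher \cite[Theorem 1.2]{FM}, both monodromy
representations of $M$ are injective with convex cocompact image. Theorem \ref{main}
therefore includes the existence of hyperbolic surface-by-surface groups and of convex
cocompact surface subgroups of mapping class groups, which was asked for in \cite{FM} and
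left open in \cite{KL}. We claim no priority for these existence statements by themselves.
The subject of this paper is the second fibering, together with the fact that a branched
cover of a product of surfaces can have hyperbolic fundamental group.

\vspace{2mm}

The proof has two independent parts. Let $\HH$ be the hyperbolic plane. We say that two
geodesics \emph{cross} if they have a transverse intersection point. The graph
$P_s\subset\HH\times\HH$ of an isometry $s$ of $\HH$ is totally geodesic. The \emph{flats}
of $\HH\times\HH$ are the products $\ell\times\ell'$ of two geodesics, and $P_s$ meets
$\ell\times\ell'$ in a single point exactly when $s\ell$ crosses $\ell'$. Branching at such
a point destroys the flat, so we first look for disjoint graphs which obstruct all flats.

\begin{theorem}\label{block}
There is a set $S$ of isometries of $\HH$, which is a finite union of cosets of a cocompact
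arithmetic Fuchsian group in its commensurator, such that
\begin{itemize}
\item[(1)] the graphs $P_s$, $s\in S$, are pairwise disjoint;
\item[(2)] for any geodesics $\ell,\ell'\subset\HH$ there is an $s\in S$ such that $s\ell$
crosses $\ell'$.
\end{itemize}
\end{theorem}

We start from the three disjoint graphs of automorphisms of a genus $2$ curve which were
used by Catanese and Rollenske \cite{CR}, and show that the flats which they fail to
obstruct are very special. These are then obstructed by a second copy of the configuration
in general arithmetic position. The second copy is taken with reversed orientation, and
this is what keeps it disjoint from the first.

Theorem \ref{block} is not sufficient. Two graphs at minimal distance are joined by a flat
strip which no other graph interrupts, and in a double cover branched along both of them
two copies of the strip close up to a flat cylinder. In the second part of the proof we
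therefore use a tower of double covers, and branch along only one lift of each graph. Thin
strips then cannot close up. The lifts are chosen at random in a deep congruence cover,
which ensures that the obstructions given by Theorem \ref{block} remain effective on every
sheet.

The CAT(0) geometry of branched covers goes back to Gromov \cite{Gr} (see \cite{CD}), and
flats in a branched cover of a product of surfaces were studied by Stadler \cite{St}. The
use of branching to remove flats is familiar from Brady \cite{Br}, and towers of fiberwise
covers combined with base change are familiar from Kodaira \cite{Ko} and Parshin \cite{Pa}.

The two features of the construction just described are visible in the characteristic
classes of $M$.

\begin{theorem}\label{extra}
The manifold $M$ constructed in the proof of Theorem \ref{main} has nonzero signature. For
each of its orientations it carries two symplectic forms whose canonical classes satisfy
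$K_1\neq\pm K_2$. It admits neither a real hyperbolic metric nor a complex structure.
\end{theorem}

Our method does not address the following

\vspace{2mm}

{\bf Questions} {\it

(1) Can a surface bundle with hyperbolic fundamental group have three or more fiberings?

(2) What is the smallest fiber genus for which it can have two?}

\vspace{2mm}

The paper is organized as follows. Theorem \ref{block} is proved in Section 2, Theorem
\ref{main} in Section 3, and Theorem \ref{extra} in Section 4.

\section{Proof of Theorem \ref{block}}

Let $X$ be the Bolza surface, i.e., the double cover of the sphere branched at the six
vertices of a regular octahedron, with its hyperbolic metric of area $4\pi$. Let
$G\subset\text{Aut}(X)$ be the preimage of the tetrahedral group $A_4$. It is the group of
the $24$ unit Hurwitz quaternions, with $-1$ acting as the hyperelliptic involution. The
quotient $X/G$ is the triangle orbifold $(3,3,4)$, of area $\pi/6$. In particular the
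elements of order $6$ have no fixed points. Set
$$
s_1=1,\qquad s_2=\tfrac12(1+{\bf i}+{\bf j}+{\bf k}),\qquad
s_3=\tfrac12(1+{\bf i}+{\bf j}-{\bf k}).
$$
For $i\neq j$ the quaternion $s_j^{-1}s_i$ has real part $\frac12$, hence order $6$. So the
graphs of the $s_i$ in $X\times X$ are disjoint (cf.\ \cite{CR}). The elements $s_2,s_3$
generate $G$, and therefore so do the two elements $s_j^{-1}s_i$, $j\ne i$, for each $i$.

We recall some facts about genus $2$ (cf.\ \cite{HS}). The hyperelliptic involution
preserves every simple closed geodesic, and hence every minimal geodesic lamination. A
nonseparating simple closed geodesic is the preimage of an embedded arc which joins two
vertices of the octahedron and misses the others. A separating one bounds two one-holed
tori, each containing three Weierstrass points.

If $Z\subset X$ is a compact connected graph or subsurface whose fundamental group has
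noncyclic image in $\pi_1(X)$, we write $A(Z)$ for the open subsurface with geodesic
boundary which is filled by $Z$. Its area is a positive multiple of $2\pi$. A complete
geodesic disjoint from $Z$ is disjoint from $A(Z)$, and if $Z,Z'$ are disjoint then so are
$A(Z),A(Z')$.

\begin{lemma}\label{noinv}
No nonempty geodesic lamination on $X$ is $G$-invariant. A nonseparating simple closed
geodesic has trivial stabilizer in $A_4$.
\end{lemma}

\begin{proof}
An invariant lamination avoids the centers of rotations of order $3$ and $4$, so it
descends to $X/G$. A complementary region there has area $\pi n-2\pi\chi$, where $n$ is the
number of its spikes and $\chi$ is its orbifold Euler characteristic. This is at least
$\pi$, $\pi/3$ or $2\pi/3$ according as the region contains no, one, or several cone points.
But $X/G$ has area $\pi/6$.

A nontrivial rotation preserving an embedded arc is an involution which fixes an interior
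point of the arc. The involutions of $A_4$ fix only vertices of the octahedron. This gives
the second statement.
\end{proof}

Let $\FF$ be the set of simple closed geodesics $c\subset X$ with the following property:
there are elements $g,h$ of order $3$ which generate $A_4$, such that $c$ crosses neither
$gc$ nor $hc$. This set is $G$-invariant.

\begin{lemma}\label{finite}
The set $\FF$ is finite.
\end{lemma}

\begin{proof}
Otherwise there are distinct $c_n\in\FF$, with the same $g,h$, which converge in the
Hausdorff topology to a connected lamination $\lambda$. No two of
$\lambda,g\lambda,g^2\lambda$ cross, and the same is true of $\lambda,h\lambda,h^2\lambda$.

Let $\mu$ be a minimal sublamination of $\lambda$. Then $\mu,g\mu,g^2\mu$ are either equal
or pairwise disjoint. A surface of genus $2$ contains neither three disjoint separating
geodesics nor three disjoint nonclosed minimal laminations. So if $\mu$ is of one of these
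two kinds, then $g\mu=\mu$, and likewise $h\mu=\mu$, contrary to Lemma \ref{noinv}. Thus
every such $\mu$ is a nonseparating closed geodesic, and $\{\mu,h\mu,h^2\mu\}$ is a pants
decomposition.

Suppose that $\lambda,g\lambda,g^2\lambda$ are pairwise disjoint. A small connected
neighborhood $Z$ of $\lambda$ contains infinitely many $c_n$, so we obtain three disjoint
translates of $A(Z)$. This is impossible for reasons of area. Hence
$\lambda\cap g^{-1}\lambda$ is nonempty, and it contains a minimal sublamination $\mu$. Now
$g\mu\subset\lambda$ crosses none of $\mu,h\mu,h^2\mu$, so it equals one of them. By Lemma
\ref{noinv}, $g$ is a power of $h$, a contradiction.
\end{proof}

Call a complete geodesic \emph{minimal} if its closure in the unit tangent bundle is a
minimal set of the geodesic flow, and \emph{simple} if it does not cross itself.

\begin{lemma}\label{survive}
Let $\ell,\ell'$ be minimal geodesics in $X$ such that no $s_i\ell$ crosses $\ell'$. Then
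$\ell$ is simple or $\ell'\in\FF$.
\end{lemma}

\begin{proof}
Suppose that $\ell$ is not simple. By recurrence, a lift of $\ell$ to $\HH$ is crossed by
infinitely many of its translates, whereas a cyclic group supplies only finitely many such
translates. So some compact subarc $Z$ of $\ell$ carries a noncyclic subgroup of
$\pi_1(X)$. Set $A=A(Z)$. Since $\ell$ crosses itself, a geodesic which does not cross it
is disjoint from it. Thus each $s_i^{-1}\ell'$ is disjoint from $Z$ and from $A$.

If $\ell'$ is not simple, define $A'$ from $\ell'$ in the same way. If $\ell'$ is simple
but not closed, let $A'$ be the open subsurface filled by its closure. In both cases each
$s_i^{-1}A'$ is disjoint from $A$. Comparing areas, we see that the closure of
$s_i^{-1}A'$ is the closure of $X\setminus\overline A$, for every $i$. Its frontier is then
a $G$-invariant multicurve, contrary to Lemma \ref{noinv}. So $\ell'$ is simple and closed.

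Set $c_i=s_i^{-1}\ell'$. If one $c_i$ crosses neither of the other two, then $c_i\in\FF$
and we are done. Otherwise the union of the $c_i$ is connected and lies in
$X\setminus\overline A$, which has area at most $2\pi$ and must be a one-holed torus. Then
$\ell'$ is nonseparating. Let $e$ be the corresponding pair of vertices of the octahedron.
The three pairs $s_i^{-1}e$ involve only three vertices in all.

If $e$ is an antipodal pair, this is impossible, because the $s_i^{-1}$ lie in different
cosets of the Klein group in $A_4$ and so take $e$ to the three different axes. Suppose
that $e$ is an edge. Since $A_4$ acts simply transitively on the edges, the $s_i^{-1}e$ are
the three sides of a face, and the $s_j^{-1}s_i$ all lie in the stabilizer of this face.
But they generate $G$, a contradiction.
\end{proof}

We now turn to arithmetic. Write $X=\Gamma\backslash\HH$ and $X/G=\Delta\backslash\HH$. Let
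$k=\Q(\sqrt2)$, and denote its two real embeddings by $\nu\mapsto\nu_1,\nu_2$. Let $D$ be
the quaternion algebra over $k$ which is ramified at the second real place and at the prime
$(\sqrt2)$, and let $\nr$ be its reduced norm. By Takeuchi \cite{Ta},
$\Delta=\OO^1/\{\pm1\}$ for a maximal order $\OO\subset D$, where the superscript indicates
norm $1$. Through the first real place $D^\times$ acts on $\HH$ and commensurates $\Delta$.
An element $x$ with $\nr(x)_1<0$ acts as a reflection if its trace is zero, and as a glide
reflection otherwise. For the standard theorems on quaternion algebras used below we refer
to \cite{Vi}.

The next lemma is a case of the equidistribution of closed geodesics along branches of a
Hecke tree (compare Aka and Shapira \cite{AS}). We include the proof.

\begin{lemma}\label{a}
There is an $a\in D^1$ with the following property. If $\ell\subset\HH$ is a lift of a
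member of $\FF$, then the images of $a\ell$ and of $a^{-1}\ell$ in $X$ each cross every
complete geodesic of $X$.
\end{lemma}

\begin{proof}
By compactness, a sufficiently long segment of a dense orbit of the geodesic flow on $X$
crosses every complete geodesic, and so do all nearby segments and their $G$-translates. It
therefore suffices to make $a^{\pm1}\ell$ $\eta$-dense in $\OO^1\backslash SL_2(\R)$, for a
prescribed $\eta>0$.

By Lemma \ref{finite} the lines $\ell$ in question are the $\OO^1$-translates of the axes
of finitely many elements $c\in\OO^1$. The second real place becomes complex in each field
$k(c)$, so there is a complex conjugation of their compositum which is nontrivial on all of
them. By Chebotarev's theorem some prime $\mathfrak p$ of $k$, of degree one and odd norm
$p$, is inert in every $k(c)$. Set $H=SL_2(\Q_p)$, $K=SL_2(\Z_p)$ and
$\Lambda=\OO[1/\mathfrak p]^1$, and let $Y=\Lambda\backslash(SL_2(\R)\times H)$. By strong
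approximation $Y/K=\OO^1\backslash SL_2(\R)$ and $H$ acts ergodically on $Y$. By \cite{HM}
this action is mixing.

Fix $c$, and let $g\in SL_2(\R)$ represent a unit vector tangent to its axis $\ell$. The
closure $T\subset K$ of $\langle c\rangle$ is an open subgroup of a nonsplit torus, so it
has finitely many orbits on ${\mathbb P}^1(\Q_p)$, all of them open. Let $U\subset K$ be an
open subgroup which preserves each of these orbits. Every vertex $v$ of the tree of $H$
lies on a ray issuing from the vertex fixed by $K$, and therefore $Uv\subset Tv$.

For $x\in\Lambda$, the image of $x\ell$ in $Y/K$ contains the points
$[xc^jg,1]=[g,c^{-j}x^{-1}]$, $j\in\Z$. Hence it contains the image of $[g,Ux^{-1}]$. Let
$\Omega$ be a small symmetric neighborhood of $1$ in $SL_2(\R)$, and cover $Y$ by finitely
many sets $[g_i\Omega,K]$. By mixing, $[g\Omega,U]x^{-1}$ meets all of them once the
$p$-adic norm of the matrix $x$ is large. Then $x\ell$ is $\eta$-dense. Now take
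$a\in\Lambda$ of large $p$-adic norm, and apply this to all $x\in a^{\pm1}\OO^1$.
\end{proof}

Let $\Sigma$ be the set of geodesics of $\HH$ whose image in $X$ is simple. It is
$\Delta$-invariant. The proof of the next lemma uses the familiar principle that lattice
points in a very thin tube lie on a rational subspace (cf.\ \cite{BL}).

\begin{lemma}\label{b}
There is a $b\in\OO$ with $b\Sigma\cap\Sigma=\emptyset$, whose norm $\nu$ satisfies
\begin{equation}\label{nu}
\nu_1<0<\nu_2,\qquad \nu\equiv-1\pmod 8.
\end{equation}
\end{lemma}

\begin{proof}
Let $R$ be large. The positive constants $c,C$ below do not depend on $R$. At least $cR^4$
integers $\nu\in k$ satisfy \eqref{nu} and $|\nu_1|,|\nu_2|\le R^2$. By Eichler's norm
theorem each of them is the norm of an element of $\OO$. Call $\nu$ \emph{bad} if
$\nu=\nr(x)$ for some $x\in\OO$ with $x\Sigma\cap\Sigma\ne\emptyset$. It suffices to show
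that only $o(R^4)$ of them are bad.

We write $|\cdot|_1$, $|\cdot|_2$ for Euclidean norms on $D$ and its exterior powers at the
two real places. Suppose that $x\ell=\ell'$ with $\ell,\ell'\in\Sigma$. After multiplying
$x$ on both sides by elements of $\OO^1$, we may assume that $x$ takes a point of $\ell$ in
a fixed compact fundamental domain of $\Delta$ to a point of the same domain. Then
$|x|_1\le CR$. Also $|x|_2\le CR$, since $\nr$ is definite at the second place. Call such
an $x$ a \emph{witness}.

The real matrices which send the two lines in $\R^2$ representing the ends of $\ell$ into
the corresponding lines for $\ell'$ form a $2$-plane in $M_2(\R)$. It depends smoothly on
the oriented geodesics $\ell,\ell'$, and it contains $x$. Let $\mathcal P$ be the set of
planes obtained from $\ell,\ell'\in\Sigma$ meeting the fundamental domain. Birman and
Series \cite{BS} showed that the members of $\Sigma$ which meet a compact set can be
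covered by polynomially many (in $n$) sets of diameter $e^{-n}$. Hence there is a $d$ such
that, for $\epsilon\le\frac12$, the subset $\mathcal P$ of the Grassmannian is covered by
$C|\log\epsilon|^d$ sets of diameter $\epsilon$.

Taking $\epsilon=R^{-13}$ divides the witnesses into $C(\log R)^d$ classes. If $x,y,z$ are
in one class, then
$$
|x\wedge y\wedge z|_1\,|x\wedge y\wedge z|_2\le CR^3\epsilon\cdot R^3 .
$$
For a nonzero element of $\bigwedge^3\OO$ this product is bounded below by a positive
constant. So each class spans a $k$-subspace of $D$ of dimension at most $2$. A class which
spans a line has at most $CR^2$ elements, and these classes contribute $o(R^4)$ in total.

Let $\mathcal V$ be the set of $2$-dimensional subspaces spanned by classes. The ring
$\Z[\sqrt2]$ is principal, so each $V\in\mathcal V$ has a primitive Pl\"ucker vector
$w\in\bigwedge^2\OO$. Its height $h(V)=|w|_1|w|_2$ is a constant multiple of the covolume
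of the rank $4$ lattice $V\cap\OO$. Let $x,y$ be witnesses in one class which span $V$. We
make three observations.
\begin{itemize}
\item[(i)] We have $h(V)\le CR^4$. Moreover $V$ contains at most $CR^4/h(V)$ witnesses,
because $x,\sqrt2x,y,\sqrt2y$ are independent lattice vectors of length at most $CR$.
\item[(ii)] We have $|x\wedge y|_1\ge cR^{-2}$. Hence at the first place $V$ is within
distance $CR^4\epsilon=CR^{-9}$ of $\mathcal P$.
\item[(iii)] Distinct subspaces of height at most $T$ are at distance at least $cT^{-2}$ at
the first place, because their Pl\"ucker vectors satisfy
$|w\wedge w'|_1|w\wedge w'|_2\ge c$ in $\bigwedge^2(\bigwedge^2D)$.
\end{itemize}
For $2\le T\le CR^4$ we have $T^{-2}\ge cR^{-8}$, so by (ii) and (iii) at most
$C(\log T)^d$ members of $\mathcal V$ have height at most $T$. By (i), the members of
height greater than $2^t$ contain at most $CR^4\sum_{i\ge t}i^d2^{-i}$ witnesses in all.
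This is an arbitrarily small fraction of $R^4$ when $t$ is large.

For fixed $t$, only finitely many $2$-dimensional subspaces $V\subset D$ have height at
most $2^t$. Each has the form $x\cdot k(z)$ with $k(z)$ a quadratic extension of $k$. So at
every prime which is inert in $k(z)$, the valuation of $\nr$ on $V\setminus\{0\}$ has a
fixed parity. The sum of the reciprocal norms of these primes diverges, and hence the
integers in $\nr(V)$ have density zero. The lemma follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{block}}

\vspace{2mm}

Let $S_+\subset\Delta$ be the preimage of $\{s_1,s_2,s_3\}$, and set
$$
S_-=aS_+b,\qquad S=S_+\cup S_- .
$$
Then $S$ is a finite union of cosets $\Gamma'u$ of $\Gamma'=\Gamma\cap a\Gamma a^{-1}$, and
it is invariant under right multiplication by $\Gamma''=\Gamma\cap b^{-1}\Gamma b$.

The graphs of the elements of $S_+$ are pairwise disjoint, and hence so are those of $S_-$.
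Suppose that the graphs of $s\in S_+$ and $t\in S_-$ meet. Then $s^{-1}t$ is a reflection.
It is represented by an element $x\in D$ of norm $\nu$ and trace $0$, so that $x^2=-\nu$.
By \eqref{nu}, $-\nu$ is a square in the completion of $k$ at $(\sqrt2)$. This is
impossible, since $D$ remains a division algebra there. This proves (1).

The pairs $(\ell,\ell')$ for which (2) fails form a closed set which is invariant under
$\Gamma''\times\Gamma'$. If it is nonempty, it contains a pair such that $\ell$ is minimal
in $\Gamma''\backslash\HH$ and $\ell'$ is minimal in $\Gamma'\backslash\HH$. Lemma
\ref{survive} applies to the images in $X$ of both $(\ell,\ell')$ and
$(b\ell,a^{-1}\ell')$.

If $\ell'$ lies over a member of $\FF$, then by Lemma \ref{a} the line $a^{-1}\ell'$ crosses
$\gamma b\ell$ for some $\gamma\in\Gamma\subset S_+$, a contradiction. If $a^{-1}\ell'$ lies
over a member of $\FF$, then $\ell'$ crosses some $\gamma\ell$, again a contradiction. So
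both $\ell$ and $b\ell$ belong to $\Sigma$, contrary to Lemma \ref{b}. \hfill$\Box$

\section{Proof of Theorem \ref{main}}

We keep the set $S$ just constructed, and from now on a \emph{graph} means one of the
$P_s$, $s\in S$. The graphs form a locally finite disjoint family which is invariant under
a cocompact group, so their mutual distances have a positive lower bound. Note that
\begin{equation}\label{dist}
\sqrt2\; d(P_s,P_t)\ge\inf_{z\in\HH}d(sz,tz).
\end{equation}

A graph which meets a flat does so either in a line or in a single point. Such a point is
called a \emph{crossing}. By Theorem \ref{block} and compactness there are $r,\theta>0$ such
that every disc of radius $r$ in a flat $\ell\times\ell'$ contains a crossing at which
$s\ell$ and $\ell'$ make an angle of at least $\theta$. We call such crossings \emph{steep}.

Choose a subgroup $\Gamma_0\subset\Gamma'$ of finite index whose nontrivial elements have
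translation length greater than $3r$, and write
$$
S=\Gamma_0u_1\sqcup\dots\sqcup\Gamma_0u_m .
$$
The graphs of the elements of $\Gamma_0u_j$, and their crossings, are said to have
\emph{color} $j$. By \eqref{dist}, distinct graphs of the same color are more than $2r$
apart.

We shall consider products $B\times F=(\Gamma_B\backslash\HH)\times(\Gamma_F\backslash\HH)$,
where $\Gamma_F\subset\Gamma_0$ and
$\Gamma_B\subset\Gamma\cap\bigcap_ju_j^{-1}\Gamma_0u_j$ are subgroups of finite index. The
graphs descend to disjoint closed colored surfaces in $B\times F$, which are transverse to
both factors. For a given $F$, they all become sections of $B\times F\to B$ after $B$ is
replaced by a finite cover.

We define towers $M_j\to B\times F$ of degree $2^j$ inductively, starting from
$M_0=B\times F$. Suppose that $M_{j-1}$ is given and is branched only over colors less than
$j$. We pull it back to a finite cover of $B\times F$ of the above kind, over whose
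surfaces of color $j$ it is a trivial covering. We then \emph{select one lift of each
surface of color $j$}. After a further pull-back, we let $M_j$ be a double cover branched
exactly along the selected lifts.

Such a double cover exists by the usual argument (cf.\ \cite{At,Ko}). By passing to covers
we may assume that the selected lifts are an even number of disjoint sections of a surface
bundle over $B$. The punctured fiber then has a class in $H^1(\,\cdot\,;\Z_2)$ which is
nonzero on every meridian. This class is invariant under monodromy over a finite cover of
$B$. The obstruction to extending it over the complement of the sections lies in
$H^2(B;\Z_2)$, and it vanishes on a double cover of $B$.

Since the graphs are disjoint, $M_j\to B\times F$ is locally either a diffeomorphism or a
double cover branched along one graph. The pull-back metric is therefore locally CAT(0)
(\cite[4.4]{Gr}, \cite{CD}). We refer to the ramification locus, in $M_j$ or in its
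universal cover $\widetilde M_j$, as the \emph{singular locus}. If $Q$ is a rectangle or a
strip in a flat, a \emph{regular lift} of $Q$ is a lift to $\widetilde M_j$ whose interior
misses the singular locus. As $\widetilde M_j$ is CAT(0), a regular lift is an isometric
embedding.

It remains to say how the lifts are selected. We first fix some constants, none of which
depends on the tower or on $j$.

There is a $\delta>0$ with the following property. Suppose that two regular lifts of
congruent rectangles to $\widetilde M_{j-1}$ have corresponding corners within distance
$\delta$. If the first meets a lift $\widetilde P$ of a graph of color $j$ over a steep
crossing at distance at least $1$ from its boundary, then the interior of the second meets
$\widetilde P$. Indeed, by convexity the two rectangles are $\delta$-close everywhere, and
the projection to $\HH\times\HH$ is an isometry on a ball of definite size about any point
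of $\widetilde P$.

The spaces $\widetilde M_j$ have the same two local models at a definite scale. So a ball
of radius $t\geq1$ in any of them is covered by $e^{Ct}$ sets of diameter $\delta$, with a
uniform $C$. Consequently there is a $C_0$ such that, for $W,L\ge1$, the regular lifts of
$W\times L$ rectangles with first corner in a given set of diameter $\delta$ fall into at
most $e^{C_0(W+L)}$ classes, within each of which corresponding corners are $\delta$-close.

Choose a prime $\mathfrak q$ of $k$, of degree one and odd norm $q$, such that
$u_1,\dots,u_m$ are represented by units of $\OO_{\mathfrak q}=M_2(\Z_q)$. Finally, set
$\kappa=1/(m(4r+4)^2)$ and fix an integer $W\geq 2r+2$ such that
\begin{equation}\label{W}
2^{-m}\kappa W>C_0+6\log q .
\end{equation}
By packing discs of radius $r+1$, we see that every $W\times W$ square in a flat contains
at least $m\kappa W^2$ steep crossings at distance at least $1$ from its boundary.

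A $W\times L$ rectangle in a flat is called \emph{$j$-rich} if it contains at least
$\kappa WL$ steep crossings of color $j$ at distance at least $1$ from its boundary. A
\emph{band} is a strip of width at most $W$ in a flat, whose two boundary lines lie in two
distinct graphs.

\begin{lemma}\label{bands}
There are finitely many bands modulo $\Gamma_B\times\Gamma_F$. Each band in
$\ell\times\ell'$ is translated along itself by an element
$(\gamma,\gamma')\in\Gamma_B\times\Gamma_F$, where $\gamma$ and $\gamma'$ are hyperbolic
with axes $\ell$ and $\ell'$.
\end{lemma}

\begin{proof}
If a band is bounded by $P_s$ and $P_t$, then $\ell$ is the axis of the fixed point free
isometry $s^{-1}t$, and $\ell'=s\ell$. So the band is determined by the two graphs, and
only finitely many bands meet a compact set. Since $\Gamma_B\times\Gamma_F$ is cocompact,
there are finitely many orbits, and the stabilizer of each band acts cocompactly on it. A
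translation along the band is nontrivial in both factors, because the boundary lines lie in
graphs.
\end{proof}

\begin{proposition}\label{select}
The selections can be made in such a way that for each $j$ there is a multiple $L_j$ of $W$
with the following property. Neither a band containing a crossing of color $j$, nor a
$j$-rich $W\times L_j$ rectangle, has a regular lift to $\widetilde M_j$.
\end{proposition}

\begin{proof}
Suppose that $M_{j-1}$ has been constructed. After a base change we obtain a tower
$N\to B\times F$ which is trivial over each surface of color $j$. Let
$\Delta(n)\subset\Delta$ be the image of the principal congruence subgroup of level
$\mathfrak q^n$, which has index at most $q^{3n}$. Let $B_n,F_n$ correspond to
$\Gamma_B\cap\Delta(n)$ and $\Gamma_F\cap\Delta(n)$, and let $N_n$ be the pull-back of $N$
to $B_n\times F_n$. Here $n$ is a large multiple of $W$, and $L_j$ will be $n$. The
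constants $c,C$ below may depend on $N$ and $W$, but not on $n$.

For each connected surface of color $j$ in $B_n\times F_n$, select one of its $2^{j-1}$
lifts to $N_n$ uniformly at random, and do so independently for different surfaces. A
regular lift to $\widetilde M_j$ projects to a regular lift to $\widetilde N$ whose
interior misses the preimage of the selected surfaces. So it suffices to show that, with
probability tending to $1$, the interior of every regular lift to $\widetilde N$ of a band
or rectangle as in the statement meets this preimage. If a given lift has crossings which
lie over $t$ different surfaces of color $j$, then the probability that none of them is on
a selected surface is at most
\begin{equation}\label{prob}
(1-2^{1-j})^t\le\exp(-2^{-m}t).
\end{equation}
Note also that if two graphs $P_u,P_{u'}$ of color $j$ lie over the same surface in
$B_n\times F_n$, then $u'u^{-1}\in\Delta(n)$, by the choice of $\mathfrak q$.

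\vspace{1mm}

{\it Rectangles}. A nontrivial element of $\Delta(n)$ has a representative of trace
$\tau\ne2$ with $\tau\equiv2\pmod{\mathfrak q^n}$ and $|\tau_2|\le2$. Hence
$|\tau_1-2|\ge q^n/4$, and its translation length is at least $2n$ for large $n$. By
\eqref{dist}, distinct graphs over the same surface are at least $\sqrt2\,n$ apart, which
exceeds the diameter of a $W\times n$ rectangle. So the crossings of color $j$ in such a
rectangle lie over different surfaces.

Modulo $\pi_1(N_n)$, the regular lifts of $j$-rich $W\times n$ rectangles fall into at most
$Cq^{6n}e^{C_0(W+n)}$ classes as above. By the choice of $\delta$ it is enough to treat one
member of each class, using its $\kappa Wn$ steep crossings. By \eqref{prob} the
probability of a failure is at most
$$
Cq^{6n}e^{C_0(W+n)}\exp(-2^{-m}\kappa Wn),
$$
which tends to $0$ by \eqref{W}.

\vspace{1mm}

{\it Bands}. Consider a band in $\ell\times\ell'$ which contains a crossing with a graph
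$P_u$ of color $j$, and let $(\gamma,\gamma')$ be as in Lemma \ref{bands}. Set
$\alpha=\gamma'$ and $\beta=u\gamma u^{-1}$. Their axes $\ell'$ and $u\ell$ cross, so
$\alpha\ne\beta$. After replacing $(\gamma,\gamma')$ by a power, we may regard
$\alpha,\beta$ as matrices in $SL_2(\Z_q)$ which are congruent to $1$ modulo $q$.

The band has a crossing with the graph of $\alpha^i\beta^{-i}u$ for every $i\in\Z$. If the
graphs with indices $i,i'$ lie over the same surface in $B_n\times F_n$, then
$\alpha^{i-i'}\equiv\beta^{i-i'}\pmod{q^n}$. Taking $q$-adic logarithms gives
$$
(i-i')(\log\alpha-\log\beta)\equiv0\pmod{q^n}.
$$
Since $\log\alpha\ne\log\beta$, the crossings of the band lie over at least $cq^n$
different surfaces. By Lemma \ref{bands}, and since $\Delta(n)$ is normal in $\Delta$, one
constant $c$ serves for all bands. There are at most $Cq^{6n}$ regular lifts of bands
modulo $\pi_1(N_n)$. So the probability of a failure is at most
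$Cq^{6n}\exp(-2^{-m}cq^n)$, which also tends to $0$.
\end{proof}

Let $\pi:M=M_m\to B\times F$ be the resulting tower. A regular lift to $\widetilde M$
projects to a regular lift to each $\widetilde M_j$, so the conclusions of Proposition
\ref{select} hold in $\widetilde M$ for all $j$ at once. The reason for selecting only one
lift of each surface is contained in the following

\begin{lemma}\label{forest}
Let $J\to B\times F$ be a compact arc which passes at most once through the surfaces of
each color. Then the pull-back $J\times_{B\times F}M$ is a finite forest.
\end{lemma}

\begin{proof}
The pull-back of $M_0$ is $J$. The pull-back of $M_j$ is a double cover of the pull-back of
$M_{j-1}$, branched over at most one point. A double cover of a tree which is branched over
at most one point consists of two copies of the tree, either disjoint or joined at that
point. The lemma follows by induction.
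\end{proof}

Next we describe the flat planes of $\widetilde M$, i.e., the isometrically embedded
Euclidean planes (compare \cite{St}).

\begin{lemma}\label{planes}
A flat plane $E\subset\widetilde M$ meets the singular locus in a locally finite, possibly
empty, family of parallel lines. There is a flat $\Pi\subset\HH\times\HH$ into which each
component of the complement of these lines is mapped isometrically.
\end{lemma}

\begin{proof}
A component $P$ of the singular locus is convex and is mapped isometrically onto a graph.
Let $x\in E\cap P$. The space of directions at $x$ is the spherical join of the circle of
directions tangent to $P$ with a circle of length $4\pi$. The directions of $E$ form an
isometrically embedded circle of length $2\pi$ in it. If this circle contained no direction
tangent to $P$, it would project to a great circle of $S^3$ disjoint from the branch
circle. Such a great circle links the branch circle once, so it has no closed lift of
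length $2\pi$.

Thus $E$ contains a direction tangent to $P$. The opposite direction in $E$ is at distance
$\pi$ from it, and hence is also tangent to $P$. Geodesics issuing from $x$ in these
directions initially stay in $P$. So every point of the closed convex set $E\cap P$ is an
interior point of a segment in $E\cap P$. This set has no interior in $E$, because $P$ is
negatively curved. Hence it is a line. Different components $P$ give disjoint, hence
parallel, lines.

Away from these lines $E$ is mapped to a totally geodesic flat surface in $\HH\times\HH$,
so each complementary component is mapped isometrically into a flat. A geodesic in a graph
is nonconstant in both factors, so it lies in only one flat. Adjacent components are
therefore mapped into the same flat.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}}

\vspace{2mm}

(1) The branch surfaces are transverse to both factors, so both projections of $M$ are
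submersions. A branched double cover of surfaces with nonempty branch set is surjective on
fundamental groups, and this property survives composition and pull-back to unbranched
covers. So the fiber of $M\to B$ is connected and its fundamental group surjects onto
$\pi_1(F)$. It follows that $M\to F$ also has connected fibers, and that the two fiber
subgroups are different. The fibers are branched covers of $F$ and of $B$, so they have
genus at least $2$.

(2) Suppose that $E\subset\widetilde M$ is a flat plane, and let $\Pi$ be as in Lemma
\ref{planes}. The lines of $\Pi$ which lie in graphs are disjoint. They divide $\Pi$ into
closed \emph{cells}, which are strips or half-planes, or all of $\Pi$ if there are no such
lines. The image $\Pi_0$ of $E$ is a union of cells, and each of these cells has a regular
lift contained in $E$.

Suppose that one of them has width greater than $W$, possibly infinite. Then it contains a
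$W\times L$ rectangle with $L=L_1\cdots L_m$. Cut this rectangle into $W\times W$ squares.
For some $j$, the squares contain altogether at least $\kappa WL$ steep crossings of color
$j$ at distance at least $1$ from their boundaries. Hence one of the $L/L_j$ consecutive
$W\times L_j$ subrectangles is $j$-rich, contrary to Proposition \ref{select}.

So every cell in $\Pi_0$ is a band, and by Proposition \ref{select} it contains no
crossing. By the choice of $r$, it follows that $\Pi_0$ is a strip of width at most $2r$.
Let $J$ be a segment which runs perpendicularly across $\Pi_0$. Each graph meets $J$ at
most once, and the graphs which meet $J$ have different colors, since they are within
distance $2r$ of each other. The preimage of $J$ in $E$ is a complete line, perpendicular
to the singular lines. It defines a locally isometric map of $\R$ into
$J\times_{B\times F}M$. This is impossible, because the target is a finite forest by Lemma
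\ref{forest}.

Thus the proper cocompact CAT(0) space $\widetilde M$ contains no flat plane. By the Flat
Plane Theorem \cite[III.H.1.5]{BH} it is Gromov hyperbolic, and so is $\pi_1(M)$.
\hfill$\Box$

\section{Proof of Theorem \ref{extra}}

Pull all the stages $M_j$ back to the final product $B\times F$, in which we may assume
that every colored surface is a section over $B$. Each color then consists of
$e=[\Gamma_0:\Gamma_F]$ sections. A section of color $j$ is the graph of a covering map
$B\to F$, so it has self-intersection $\epsilon_j\chi(B)$, where $\epsilon_j=\pm1$
according as $u_j$ preserves or reverses orientation. Its selected lift to $M_{j-1}$ has
the same self-intersection. Hirzebruch's formula \cite{Hi} gives
$$
\text{sign}(M_j)=2\,\text{sign}(M_{j-1})-\tfrac12\,\epsilon_j\,e\,\chi(B),
$$
and hence
$$
\text{sign}(M)=-\tfrac12\,e\,\chi(B)\sum_{j=1}^m\epsilon_j2^{m-j}.
$$
The sum is odd, so $\text{sign}(M)\ne0$. In particular $M$ has no real hyperbolic metric.

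Write the ramification locus of $\pi$ as $R_+\cup R_-$, where $R_\pm$ lies over the graphs
of $S_\pm$, and orient both parts by the projection to $B$. Both are nonempty. The
projection to $F$ preserves the orientation of $R_+$ and reverses that of $R_-$. By
Thurston \cite{Th}, each of the two fiberings gives a symplectic form compatible with the
orientation of $M$, whose canonical class is the sum of the canonical classes of the base
and of the vertical tangent bundle. The fiberwise Riemann--Hurwitz formula gives
$$
K_1=\pi^*K_{B\times F}+[R_+]+[R_-],\qquad K_2=\pi^*K_{B\times F}+[R_+]-[R_-].
$$
Each of the three terms is positive on a fiber of $M\to B$, so $K_1\neq\pm K_2$. Reversing
the orientation of $F$ reverses that of $M$ and interchanges $R_+$ and $R_-$. So the same
conclusion holds for the other orientation.

Finally, suppose that $M$ has a complex structure. The manifold $M$ is aspherical, with
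$\chi(M)>0$. Since $\pi^*$ is injective on rational cohomology, $b_1(M)\ge8$ and
$b_2^+(M)>1$ for either orientation. By the Enriques--Kodaira classification $M$ is a
minimal surface of general type. Its only Seiberg--Witten basic classes are then $\pm K_M$
(cf.\ \cite{Mo}). But $K_1$ and $K_2$ are both basic classes by Taubes \cite{T}, a
contradiction. \hfill$\Box$

\end{document}
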